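\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\Poly}{\mathcal P\mathsf{oly}}
\newcommand{\Subd}{\mathcal S\mathsf{ubd}}
\newcommand{\sE}{\mathsf E}
\newcommand{\sy}{\mathsf y}
\newcommand{\cU}{\mathcal U}
\newcommand{\loc}{\mathsf{loc}}
\DeclareMathOperator{\Lin}{\mathsf{Lin}}
\DeclareMathOperator{\Sub}{\mathsf{Sub}}
\DeclareMathOperator{\Emb}{\mathsf{Emb}}
\DeclareMathOperator{\Tri}{\mathsf{Tri}}
\DeclareMathOperator{\Form}{\mathsf{Form}}
\DeclareMathOperator{\Fl}{\mathsf{Fl}}
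\DeclareMathOperator{\Mono}{\mathsf{Mono}}
\DeclareMathOperator{\Map}{\mathsf{Map}}
\DeclareMathOperator{\Diff}{\mathsf{Diff}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\Psh}{\mathsf{PShv}}
\DeclareMathOperator{\st}{\mathsf{st}}
\DeclareMathOperator*{\colim}{\mathsf{colim}}
\DeclareMathOperator*{\limit}{\mathsf{lim}}

\begin{document}

\title{A manifold hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that closed smooth manifolds, with their spaces of embeddings, embed fully faithfully into presheaves on a category of finite simplicial complexes and linear embeddings, and we characterize the image. This is a precise form of the hypothesis of Ayala, Francis and Rozenblyum that a manifold is encoded by a moduli space of its stratifications. It gives a calculus of embeddings which converges in every dimension and codimension, and so recovers exotic smooth structures, diffeomorphism groups, and spaces of knotted surfaces in $4$-manifolds. The main geometric input is that the moduli space of smooth triangulations of a closed manifold is contractible, even relative to a moving subpolyhedron.
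\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Ayala, Francis and Rozenblyum \cite{AFR1} developed their theory of stratified spaces toward the hypothesis that a manifold should be recoverable from an $\infty$-categorical moduli space of its stratifications. Their stratified homotopy hypothesis, the full faithfulness of the exit-path functor, concerns stratified homotopy types; it does not see diffeomorphism types. In the sequel \cite{AFR2} they express the hope that stratifications will reach beyond the range in which Goodwillie--Weiss embedding calculus converges, and they single out surfaces in $4$-manifolds. The present work proves a form of their hypothesis which does this, for smooth manifolds of all dimensions.

\smallskip

Let $\Poly$ be the following topological category. An object is a finite simplicial complex. A morphism $L\to K$ is a \emph{linear embedding}: an injection which carries each simplex affinely into a simplex. Morphisms are topologized by letting the image of each vertex move within an open simplex of $K$, so that mapping spaces are finite-dimensional semialgebraic manifolds. A smooth manifold $M$ determines the presheaf
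\[
\sE_M\colon K\longmapsto \Emb(K,M)
\]
of embeddings which are smooth on each simplex. Such an embedding stratifies $M$ by the open simplices and their complement. We regard the $\infty$-category of elements $\Poly_{/M}$, with its projection to $\Poly$, as the moduli space of polyhedral stratifications of $M$.

\begin{mainthm}\label{A}
For each closed smooth manifold $M$, and each smooth manifold $N$ without boundary, the canonical map
\[
\Emb(M,N)\longrightarrow \Map_{\Psh(\Poly)}(\sE_M,\sE_N)
\]
is an equivalence of spaces.
\end{mainthm}

In particular $\Diff(M)\simeq\Aut(\sE_M)$, and two closed manifolds are diffeomorphic if and only if their presheaves are equivalent. Since $\sE_M$ is empty on complexes of dimension greater than $\dim M$, the space of embeddings of a closed surface in a $4$-manifold is computed by complexes of dimension at most two. If one probes with disjoint unions of disks instead of complexes, the right side becomes the limit of the Goodwillie--Weiss tower \cite{We,BW}. The comparison map is then an equivalence in codimension at least three \cite{GW,GK}, but not in general \cite{KnK,KrK}.

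Theorem~\ref{A} is not an instance of the Yoneda lemma. The value of a map $\sE_M\to\sE_N$ on a triangulation of $M$ is only a piecewise smooth embedding, which could a priori have creases and knotted cone points. These are removed by naturality with respect to linear embeddings.

\smallskip

We next identify the presheaves which arise. The \emph{local part} of a presheaf $F$ is
\[
F^{\loc}(K)\simeq\limit_{\sigma\in K}F\bigl(\st(\sigma)\bigr),
\]
the limit of its values on closed stars. A vector bundle $V$ determines a presheaf $\Form_V$ of nondegenerate $V$-valued $1$-forms (\S\ref{sec.forms}). We call $F$ a \emph{manifold presheaf} if, for some $n$, it satisfies the following conditions.
\begin{itemize}
\item {\bf Euclidean:} $F^{\loc}\simeq\Form_V$ for a vector bundle $V$ of rank $n$ over some space.
\item {\bf Flexible:} for each subdivision $L'\to L$, the map $F(L)\to F(L')$ is the base change of $F^{\loc}(L)\to F^{\loc}(L')$.
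\item {\bf Triangulable:} some element of $F$, defined on a complex which is a closed $n$-manifold, becomes final once subdivisions are inverted (Definition~\ref{def.tri}).
\end{itemize}

\begin{mainthm}\label{B}
The functor $M\mapsto\sE_M$ is an equivalence from the $\infty$-category of closed smooth manifolds and smooth embeddings to the $\infty$-category of manifold presheaves.
\end{mainthm}

The following is the principal geometric step.

\begin{mainthm}\label{C}
For each closed smooth manifold $M$, the $\infty$-category of smooth triangulations of $M$ and linear subdivisions among them is weakly contractible. The same holds for the triangulations which contain a subdivision of a given embedded complex.
\end{mainthm}

Whitehead's theorem \cite{Wh1} says that this category is nonempty and connected. The difficulty in going further is that two moving triangulations have no continuously moving common subdivision, even in a flat manifold: as they pass through one another, small cells collapse. We therefore cut by generic polyhedra chosen only locally in the parameter space, and control the choices by an induction on connectivity.

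One consequence is a description of the moduli space of smooth manifolds by finite-dimensional linear data. For a simplex $\sigma$ of a triangulated $n$-manifold, let $\Fl(\sigma)$ be the space of simplexwise linear homeomorphisms from its tangent cone to $\RR^n$, modulo $\mathsf{GL}_n(\RR)$.

\begin{maincor}\label{D}
For every $n$ there is an equivalence
\[
\coprod_{[M]}\mathsf B\Diff(M)~\simeq~\colim_K~\limit_{\sigma\in K}\Fl(\sigma).
\]
Here $[M]$ runs over diffeomorphism classes of closed smooth $n$-manifolds, and the colimit is over triangulated closed $n$-manifolds and their subdivisions.
\end{maincor}

\subsection*{Future works and problems}
Our stratifications are polyhedral, and we do not use the conically smooth $\infty$-category $\mathsf c\mathcal B\mathsf{un}$ of \cite{AFR1}. We also retain the projection to $\Poly$ as part of the moduli space. The following are not proved here.

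\begin{problem}
Prove an analogue of Theorem~\ref{A} for the disk-stratified objects of $\mathsf c\mathcal B\mathsf{un}$, and extend Theorem~\ref{A} to noncompact $M$.
\end{problem}

\begin{problem}
Decide whether the abstract $\infty$-category $\Poly_{/M}$ determines $M$.
\end{problem}

\begin{problem}
Restricting to complexes of dimension at most $k$ places $\Emb(M,N)$ at the top of a finite tower. Identify its layers.
\end{problem}

\subsection*{Relation to previous works}
The closest precedent for Theorem~\ref{C} is Mn\"ev's theorem \cite{Mn} that the category of combinatorial triangulations of a PL manifold, with abstract assemblies as morphisms, is a classifying space for its PL homeomorphism group. Families of Whitehead triangulations also appear in Lurie's lectures \cite{Lu3}. There, families are piecewise linear or piecewise smooth in the parameter, and simplices of the total space may collapse in special fibers. Our families are continuous in the $C^\infty$ topology on a fixed complex. Our method of cutting is a variant of the semi-simplicial resolutions by general position of Galatius and Randal-Williams \cite{GRW}.

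Tillmann \cite{Ti} extended embedding calculus to sources which are simplicial complexes. Here complexes are the probes. The h-principle of \S\ref{sec.h} is a form, for a fixed triangulation, of the smoothing theory of Munkres \cite{Mu2}, Burghelea--Lashof \cite{BL} and Lashof \cite{La}. Its proof uses the idea of small corrections along a skeleton, as in Gromov's work \cite{Gr}. The spaces $\Fl(\sigma)$ go back to Cairns \cite{Ca} and Kuiper \cite{Ku}. Lemma~\ref{CW} is the smoothing theorem of Cairns and Whitehead \cite{Ca,Wh2}; see also \cite{Pu}.

\subsection*{Linear overview}

{\bf Section 1} sets up families of stratified polyhedra and their transversality.

\smallskip

{\bf Section 2} proves that each nonempty sieve of subdivisions is contractible. Hence colimits over the category of subdivisions can be compared after subdividing.

\smallskip

{\bf Section 3} proves Theorem~\ref{C} in families, and deduces that $\sE_M$ is triangulable.

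\smallskip

{\bf Section 4} shows that $\sE_M$ is Euclidean, and that maps between local parts are maps of tangent bundles.

\smallskip

{\bf Section 5} proves an h-principle, which shows in particular that $\sE_N$ is flexible.

\smallskip

{\bf Section 6} deduces Theorems~\ref{A} and~\ref{B} and Corollary~\ref{D}.

\section{Stratified polyhedra}
We fix conventions, and record two stability properties of triangulations.

\subsection{Complexes}
A \emph{complex} is a finite simplicial complex $K$, which we identify with its realization in the vector space spanned by its vertices. The \emph{carrier} of $x\in K$ is the simplex $\sigma$ containing $x$ in its interior. The \emph{tangent cone} $C_xK=C_\sigma$ consists of the vectors $v$ with $x+\epsilon v\in K$ for small $\epsilon>0$.

\begin{definition}
The space $\Lin(L,K)$ of linear embeddings is the disjoint union, over the possible carriers of the images of the vertices, of subspaces of products of open simplices. A \emph{subdivision} is a bijective linear embedding, and $\Sub(L,K)$ is the space of these. The resulting topological categories are $\Poly\supset\Subd$.
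\end{definition}

We present presheaves by continuous functors to topological spaces, and then regard them $\infty$-categorically. In particular, equivalences are weak equivalences, and limits and colimits are homotopy limits and colimits. We write $\sy(K)$ for the representable presheaf on $\Poly$. A map is \emph{$k$-connected} if its homotopy fibers are $(k-1)$-connected. For a presheaf $F$ on $\Subd$, set
\[
N_q(F)=\coprod_{K_0,\dots,K_q}F(K_0)\times\Sub(K_1,K_0)\times\dots\times\Sub(K_q,K_{q-1}).
\]
A point is a \emph{chain} $x_0,\dots,x_q$ of elements of $F$, each obtained from its predecessor by a given subdivision. The realization $|F|$ of this semi-simplicial space is the colimit of $F$. We use two standard facts.
\begin{itemize}
\item Given a diagram of open subsets of a space, if those containing any given point are indexed by a weakly contractible category, then the colimit of the diagram is the space \cite[Theorem A.3.1]{Lu2}.
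\item A map of semi-simplicial spaces which is $(k-p)$-connected in each degree $p$ has $k$-connected realization \cite[Lemma 2.4]{ERW}.
\end{itemize}

Smooth manifolds have no boundary. A map $K\to N$ is \emph{smooth} if it is so on each closed simplex, and such maps carry the $C^\infty$ topology. A smooth map is an \emph{embedding} if it is bi-Lipschitz onto its image. Equivalently, it is injective and so is each differential $C_xK\to\mathsf TN$. A \emph{smooth triangulation} is a bijective embedding. Both conditions are stable under perturbations of small Lipschitz norm, the second by invariance of domain.

The \emph{secant map} of a map to $\RR^m$, on a given subdivision, is the simplexwise affine map with the same values at the vertices. Each complex has subdivisions of arbitrarily small mesh whose thickness is bounded below. On these, or on their barycentric subdivisions, the secant maps of a compact family of smooth maps converge to it uniformly in Lipschitz norm \cite[\S9]{Mu1}.

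\subsection{Families}

\begin{definition}
A \emph{stratified polyhedron} is a compact set $Y\subset\RR^m$, with a finite partition into connected strata, such that:
\begin{itemize}
\item each stratum $y$ is open in an affine subspace $E_y$;
\item near each point of $y$, the partition is invariant under small translations parallel to $E_y$;
\item $Y$ has a \emph{triangulation}, meaning a simplexwise affine homeomorphism $K\to Y$ carrying each open simplex into a stratum.
\end{itemize}
A \emph{family} $Y=(Y_b)$ over a metrizable space $B$ is required to have, locally on $B$, a continuous family of triangulations $h_b\colon J\to Y_b$ for which the induced partition of $J$ is independent of $b$. We write $\Sub(K,Y)$ for the space of pairs $(b,\phi)$ with $\phi\colon K\to Y_b$ a triangulation, topologized by $b$ and the positions of the vertices.
\end{definition}

When we describe a partition with disconnected pieces, we tacitly pass to components. By the second condition, the frontier $\partial y$ is a union of strata of smaller dimension.

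The subcomplex $\phi^{-1}(\overline y)$ is locally constant on $\Sub(K,Y)$. Indeed, if $\phi_i\to\phi$ and these subcomplexes for the $\phi_i$ all equal $K_y$, then Hausdorff limits give $\phi(K_y)=\overline y$. So the notation is consistent when $Y$ is a complex stratified by its open simplices.

\begin{lemma}\label{persist}
Let $\phi\colon K\to Y_{b_0}$ be a triangulation, and let $b$ be near $b_0$. Let $\phi'$ be a simplexwise affine map near $\phi$ which sends each vertex to the corresponding stratum of $Y_b$. Then $\phi'$ is a triangulation of $Y_b$. In particular, each point of $\Sub(K,Y)$ lies on a local section over $B$.
\end{lemma}

\begin{proof}
The map $\phi'$ is an embedding. We show by induction on $\dim y$ that it carries $\phi^{-1}(y)$ onto the corresponding stratum $y_b$. It carries $\phi^{-1}(\overline y)$ into $E_{y_b}$ and, by induction, $\phi^{-1}(\partial y)$ onto $\partial y_b$. So the image of $\phi^{-1}(y)$ is connected and closed in $E_{y_b}\smallsetminus\partial y_b$, and it is open by invariance of domain. It is therefore a component of this set, as is $y_b$. The two agree, because the images of a fixed point of $y$ under $\phi'\phi^{-1}$ and $h_bh_{b_0}^{-1}$ lie in a small ball missing $\partial y_b$. For the last assertion, move the vertices by $h_bh_{b_0}^{-1}$.
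\end{proof}

\begin{example}\label{chains}
A chain $L_q\to\dots\to L_0$ of linear embeddings stratifies $L_0$: a point is labeled by its carriers in those $L_i$ which contain it. These stratified polyhedra form a family over the space of chains. To see this, triangulate one of them. As the chain moves, move each vertex so that it keeps its barycentric coordinates in the smallest $L_i$ containing it. Lemma~\ref{persist}, applied to each $L_i$, shows that the result remains a triangulation.
\end{example}

\subsection{Transversality}
The \emph{overlay} of finitely many triangulations of $Y_b$ is the stratified polyhedron whose strata are the nonempty intersections of open simplices, one from each. The triangulations are \emph{transverse} if, for each such intersection, codimensions add in the stratum of $Y_b$ which contains it. This condition passes to subcollections.

\begin{lemma}\label{transverse}
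\begin{enumerate}
\item Transversality is an open condition on $b$ and the triangulations. Over this open set, the overlays form a family.
\item Given finitely many transverse collections in $Y_b$, the barycentric subdivision of any triangulation has arbitrarily small perturbations which can be added to each collection preserving transversality.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The closed strata of an overlay form a complex of convex polytopes. Under a small perturbation, each nonempty intersection persists and remains in general position, and we may choose a point of it continuously. These points are the vertices of a perturbation of the barycentric subdivision of the overlay. By Lemma~\ref{persist}, with one of the given triangulations in the role of $Y$, this perturbation still triangulates $Y_b$. By convexity, each of its open simplices lies in the intersection indexed by the largest cell of its flag. So the persisting intersections exhaust $Y_b$, and no new ones appear.

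(2) Each open simplex $\tau$ of a barycentric subdivision has a vertex in the same stratum $y$ as $\tau$. Let the vertices move within their strata. The evaluation map from the product of $\tau$ with the space of vertex positions to $y$ is then a submersion. By Sard's theorem, for generic positions each $\tau$ is transverse in $y$ to each stratum of each given overlay.
\end{proof}

\section{Descent for subdivisions}
We prove that colimits over $\Subd$ are insensitive to passing to finer subdivisions.

\subsection{Cutting}

\begin{definition}
Let $F$ be a presheaf on $\Subd$ with a map to a space $B$. A \emph{cutting system} consists of a set $I$ and, for each nonempty finite $S\subset I$, the following data, all decreasing as $S$ grows:
\begin{itemize}
\item an open set $U_S\subset B$;
\item a subpresheaf $F_S\subset F$ lying over $U_S$;
\item open subsets $F^S(K)\subset F(K)$ lying over $U_S$, whose elements are called \emph{transverse} to $S$.
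\end{itemize}
We require two conditions.
\begin{enumerate}
\item For each $b\in B$, the sets $S$ with $b\in U_S$ form a contractible simplicial complex. For each chain in $F$, so do the sets $S$ to which all its terms are transverse.
\item Over $F^S(K)$ there is a family of stratified polyhedra $Y_x$, each a refinement of the partition of $K$ into open simplices, such that $\phi\in\Sub(K',K)$ triangulates $Y_x$ if and only if $\phi^*x\in F_S(K')$.
\end{enumerate}
\end{definition}

\begin{example}[Cutting by triangulations]\label{cut.tri}
Let $Y$ be a family over $B$. Suppose each $x\in F(K)$ over $b$ determines a subcomplex $K_x\subset K$ and a triangulation $\psi_x\colon K_x\to Y_b$, continuously and compatibly with subdivision. Let $\cU$ be an open class of triangulations which includes a barycentric subdivision of each $Y_b$.

Take $I$ to be the set of local sections of $\cU$ over $B$. Let $U_S$ be the set on which the members of $S$ are defined and transverse, and let $Y_S$ be the family of their overlays. Put $x\in F^S$ if $\psi_x$ and the members of $S$ are transverse, and $x\in F_S$ if $\psi_x$ triangulates $Y_S$.

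By Lemmas~\ref{persist} and~\ref{transverse}(2), each finite subcomplex of either simplicial complex in (1) lies in a cone. This gives (1). For (2), refine $K_x$ by the overlay of $\psi_x$ with $S$, and leave the other open simplices of $K$ unchanged. The triangulations supplied by Lemma~\ref{transverse}(1) extend over $K$ by coning from barycenters, so this is a family.
\end{example}

\begin{lemma}\label{cutting}
Let $F\to B$ have a cutting system, and let $k\geq0$. Suppose that:
\begin{itemize}
\item $|\Sub(-,Y)|\to B'$ is $k$-connected for every family $Y$ over any base $B'$;
\item $|F_S|\to U_S$ is $k$-connected for every $S$, and is an equivalence if $S$ is a singleton.
\end{itemize}
Then $|F|\to B$ is $(k+1)$-connected.
\end{lemma}

\begin{proof}
Put $H=\colim_S|F_S|$. By (1), $\colim_SU_S\simeq B$. After ordering $I$, both colimits are realizations of semi-simplicial spaces. The map between these is an equivalence in degree $0$ and $k$-connected in all degrees. So $H\to B$ is $(k+1)$-connected.

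Let $N^S_q\subset N_q(F)$ be the open set of chains whose terms are all transverse to $S$. By (1), $\colim_SN^S_q\simeq N_q(F)$. Let $W^S_{q,r}\subset N_{q+r+1}(F)$ consist of the chains whose first $q+1$ terms are transverse to $S$ and whose last $r+1$ terms lie in $F_S$. By (2), its realization in $r$ is $|\Sub(-,Y)|$ for the family $Y_{x_q}$ over $N^S_q$. So this realization has a $k$-connected projection to $N^S_q$.

Let $W$ be the colimit over $S$ of the realizations in $q$ and $r$. Retaining the first $q+1$ terms thus defines a $k$-connected map $W\to|F|$. Retaining the last $r+1$ terms defines a map which factors through $H$. The two maps are homotopic over $B$, by way of the joins $\Delta^q\times\Delta^r\times[0,1]\to\Delta^{q+r+1}$.

Now pass to homotopy fibers over $b\in B$. The map $W_b\to|F|_b$ is surjective on $\pi_i$ for $i\leq k$, and it factors through the nonempty $k$-connected space $H_b$. So $|F|_b$ is $k$-connected.
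\end{proof}

\subsection{Sieves}

\begin{theorem}\label{sieves}
Let $Y$ be a family over $B$, and let $\cU\subset\Sub(-,Y)$ be an open subpresheaf with an element over each point of $B$. Then $|\cU|\to B$ is an equivalence.
\end{theorem}

\begin{proof}
We show by induction on $k$ that all such maps are $k$-connected, the case $k=0$ being clear. Apply Example~\ref{cut.tri} with $F=\cU$. Then $F_S=\Sub(-,Y_S)$. If $S$ consists of a single section, with domain complex $J$, then $F_S\cong U_S\times\Sub(-,J)$, whose colimit is $U_S$. Lemma~\ref{cutting} gives the inductive step.
\end{proof}

So the first hypothesis of Lemma~\ref{cutting} holds for every $k$.

\begin{definition}
A map $F\to G$ of presheaves on $\Subd$ is a \emph{local equivalence} if each lifting problem of $\partial D^k\to D^k$ against $F(K)\to G(K)$, for $k\geq 0$, can be solved up to homotopy after restricting along some subdivision $K'\to K$.
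\end{definition}

\begin{cor}\label{descent}
A local equivalence $F\to G$ induces an equivalence $|F|\simeq|G|$.
\end{cor}

\begin{proof}
Two subdivisions of a complex have a common subdivision. So the nonempty sieves form a Grothendieck topology on the $\infty$-category $\Subd$. A sieve on $K$ is a subpresheaf of $\Sub(-,K)$ made up of path components, so it is open. By Theorem~\ref{sieves}, each covering sieve has contractible colimit. Hence each constant presheaf $Z$ is a sheaf.

The hypothesis says that $F\to G$ and its iterated diagonals are locally surjective on components. So the sheafification of $F\to G$ is $\infty$-connective \cite[\S6.5.1]{Lu1}. Therefore $\Map(|G|,Z)\to\Map(|F|,Z)$ is an equivalence for each truncated space $Z$, which proves the claim.
\end{proof}

\section{The moduli space of triangulations}
We prove Theorem~\ref{C} by inserting boxes into moving triangulations, one chart at a time. Throughout this section $M\subset\RR^m$ is a closed smooth $n$-manifold, with tubular retraction $\rho$.

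\subsection{Patches}

\begin{definition}
A \emph{family of patches} over $B$ is a family $A$ of stratified polyhedra with maps $a_b\colon A_b\to M$, such that $(b,\psi)\mapsto a_b\psi$ is a continuous map $\Sub(J,A)\to\Emb(J,M)$ for each complex $J$. It is a \emph{patch} if $B$ is a point.

The space $\Tri_A(K)$ consists of the pairs $(b,f)$ for which $f\colon K\to M$ is a smooth triangulation, $K_A:=f^{-1}a_b(A_b)$ is a subcomplex, and $a_b^{-1}f\colon K_A\to A_b$ is a triangulation. For the empty patch we write $\Tri(K)$.
\end{definition}

As before, $K_A$ is locally constant and $a_b^{-1}f$ varies continuously. So Example~\ref{cut.tri} applies to $\Tri_A$.

\begin{lemma}[Isotopy extension]\label{isotopy}
Let $f_u\colon K\to M$ be smooth triangulations parametrized by a disk, and let $J\subset K$ be a subcomplex. Let $g_{u,t}\in\Emb(J,M)$, for $t\in[0,1]$, be a continuous family with $g_{u,0}=f_u|_J$. After subdividing $K$, there is a continuous family of smooth triangulations $f_{u,t}$ with $f_{u,0}=f_u$ and $f_{u,t}|_J=g_{u,t}$.
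\end{lemma}

\begin{proof}
For a map $v$ from a subset of $M$ to $\RR^m$, let $\|v\|$ be the sum of its supremum norm and its Lipschitz constant. There is $\epsilon_0>0$ such that $p\mapsto\rho(p+v(p))$ is a bi-Lipschitz homeomorphism of $M$ whenever $v$ is defined on $M$ and $\|v\|<\epsilon_0$.

Put $v_{u,t}=g_{u,t}-g_{u,0}$. By treating one short time interval after another, we may assume $\|v_{u,t}g_{u,0}^{-1}\|<\epsilon$, for an $\epsilon$ to be chosen depending only on $M$. It suffices to find a continuous family of extensions $\widetilde v_{u,t}$, smooth on a subdivision of $K$, with $\widetilde v_{u,0}=0$ and $\|\widetilde v_{u,t}f_u^{-1}\|<\epsilon_0$. For then $f_{u,t}=\rho(f_u+\widetilde v_{u,t})$ is as required. These conditions are convex, so by a partition of unity we may work near a single parameter $(u,t)$.

Choose a PL retraction $r$ onto $J$ from a neighborhood, and a PL cutoff function $\lambda$. Then $e(v)=\lambda\cdot(v\circ r)$ is a linear extension operator. It is bounded in Lipschitz norm, and it preserves smoothness up to subdivision.

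Let $\overline f$ and $\overline v$ be close secant approximations of $f_u$ and $v_{u,t}$. Each coordinate $h$ of $\overline v\,\overline f^{-1}$ is a PL function on the polyhedron $\overline f(J)\subset\RR^m$, whose size and Lipschitz constant are below $2\epsilon$. Its McShane extension
\[
p\longmapsto\min_{q\in\overline f(J)}\bigl(h(q)+2\epsilon|p-q|_{\ell^1}\bigr),
\]
truncated to $[-2\epsilon,2\epsilon]$, is again PL. Composing with $\overline f$, we obtain a PL extension $w$ of $\overline v$ to $K$ with $\|wf_u^{-1}\|\leq C\epsilon$, where $C$ depends only on $m$. Take $\epsilon<\epsilon_0/(C+1)$. If the secant approximations are close enough, then $w+e(v_{u',t'}-\overline v)$ is the required extension for $(u',t')$ near $(u,t)$. When $t=0$ we take $w=0$, and we use only these local solutions along $t=0$.
\end{proof}

\begin{cor}\label{fibers}
Suppose the polyhedron $A_b$ is independent of $b$, so that only $a_b$ varies. Then the homotopy fiber of $|\Tri_A|\to B$ over $b$ is $|\Tri_{A_b}|$.
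\end{cor}

\begin{proof}
Apply Lemma~\ref{isotopy} with $J=K_A$, along paths in $B$. It shows that the inclusion of the fiber of $\Tri_A\to B$ into the homotopy fiber is a local equivalence. Now use Corollary~\ref{descent}, and the stability of colimits of spaces under base change.
\end{proof}

Fix a chart $\chi$ from an open subset of $M$ onto $\RR^n$, and put $Q_r=\chi^{-1}[-r,r]^n$. A patch $(A,a)$ is \emph{straight} if $\chi a$ is affine on each closed stratum whose image meets $Q_3$. For such a patch, let $\Tri^\chi_A(K)$ be the space of pairs $(r,f)$, with $2<r<3$ and $f\in\Tri_A(K)$, for which $\chi f$ is affine on each simplex whose image meets $Q_r$.

\begin{lemma}\label{straight}
For a straight patch, $|\Tri^\chi_A|\to|\Tri_A|$ is an equivalence.
\end{lemma}

\begin{proof}
We check that the map is a local equivalence. Let $f_u\in\Tri_A(K)$, for $u\in D^k$, be given with lifts $r_u$ over $\partial D^k$. Choose $2<r'<r_0<3$ with $r_0\leq r_u$ for all $u$, and deform $r_u$ to $r'$. Choose a bump function $\beta$, supported in the interior of $Q_3$ and equal to $1$ on $Q_{r_0}$. On a fine subdivision, deform $f=f_u$ in the chart by
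\begin{equation}\label{deform}
\chi f_t=\chi f+t\,\beta(f)\cdot\bigl(\mathsf{sec}(\chi f)-\chi f\bigr),
\end{equation}
where $\mathsf{sec}$ denotes the secant map. This deformation is small in Lipschitz norm, and it is stationary on $K_A$. So it remains in $\Tri_A$.

A simplex whose image under $f_t$ meets $Q_{r'}$ has image under $f$ in $Q_{r_0}$. On such a simplex $\chi f_1$ is affine. For $u\in\partial D^k$ the deformation is stationary there, so it remains in $\Tri_A^\chi$.
\end{proof}

\subsection{Contractibility}

\begin{theorem}\label{patches}
For each family of patches $A$ over $B$, the map $|\Tri_A|\to B$ is an equivalence.
\end{theorem}

Theorem~\ref{C} is the case of a single patch which is a complex.

\begin{proof}
We first treat a single patch. Choose charts $\chi_1,\dots,\chi_l$ whose unit cubes $C_j=\chi_j^{-1}[-1,1]^n$ cover $M$. We prove the following by downward induction on $j$.
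\begin{itemize}
\item[$(\ast_j)$] If the interior of $a(A)$ contains $C_1\cup\dots\cup C_j$, then $|\Tri_A|$ is contractible.
\end{itemize}
If $j=l$, then $a(A)=M$ and $\Tri_A=\Sub(-,A)$, so Theorem~\ref{sieves} applies. Assume $(\ast_j)$, let $(A,a)$ satisfy the hypothesis of $(\ast_{j-1})$, and put $\chi=\chi_j$.

\medskip\noindent
{\bf Straightening the patch.}
Let $\beta$ be a bump function supported in $Q_5$ and equal to $1$ on $Q_4$. For a triangulation $T$ of $A$ with small mesh, let $a^T_t$ be the deformation~(\ref{deform}) of $a$, formed with secants on $T$. Call $T$ \emph{fine} if the following hold:
\begin{itemize}
\item each $a^T_t$ is an embedding;
\item the image of $a^T_1$ contains $C_1\cup\dots\cup C_{j-1}$ in its interior;
\item each simplex whose image under $a^T_1$ meets $Q_3$ is carried by $a$ into the interior of $Q_4$, and has diameter less than $1$ under $\chi a_1^T$.
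\end{itemize}
These conditions are open; the second is stable under uniformly small changes of an embedding, by a degree argument. By secant approximation, some barycentric subdivision is fine.

Cut by fine triangulations, as in Example~\ref{cut.tri}. By Lemma~\ref{cutting}, it suffices to show that $|\Tri_{A_S}|$ is contractible for each overlay $A_S$. Choose $T\in S$. By Corollary~\ref{fibers}, with base $[0,1]$, we may replace $a$ by $a_1^T$.

We may therefore assume that $A$ refines a complex $T$ on which $a$ is smooth, and that the simplices of $T$ meeting $Q_3$ are affine in the chart, with diameter less than $1$. In particular $A$ is straight.

\medskip\noindent
{\bf Inserting boxes.}
We define a cutting system on $F=\Tri_A^\chi$, with all $U_S$ a point. Let $I$ be the set of boxes $\prod_i[s_i^-,s_i^+]$ in the chart, with $-2<s_i^-<-1$ and $1<s_i^+<2$. Each box partitions $M$ into its open faces and its exterior. For finite $S\subset I$, let $A^S$ be the union of $a(A)$ with the boxes of $S$, partitioned by intersecting all these partitions with that of $A$.

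This is a straight patch, realized in Euclidean space as follows. Let $V_0$ be the set of vertices of $T$ which lie in $Q_3$, and $V_1$ the set of the others. Map $T$ to $\RR^n\times\RR^{V_1}$ simplexwise affinely, by $v\mapsto(\chi a(v),0)$ on $V_0$ and $v\mapsto(0,e_v)$ on $V_1$. This is an embedding, and it agrees with $(\chi a,0)$ on each simplex meeting $Q_2$. Now adjoin the boxes in $\RR^n\times\{0\}$.

Put $F_S=\Tri^\chi_{A^S}$. The patch $A^S$ satisfies the hypothesis of $(\ast_j)$. So $|F_S|$ is contractible by Lemma~\ref{straight}.

For $x=(r,f)\in F(K)$, let $K_1$ be the subcomplex generated by the simplices whose images meet $Q_2$. Call $x$ transverse to $S$ if each open simplex of $K_1$ is transverse, under $\chi f$, to each intersection of bounding hyperplanes of boxes of $S$. Let $Y_x$ be $K$, refined by the preimages of the partitions given by the boxes. Its triangulations are exactly the subdivisions which pull $x$ back into $F_S$.

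Consider an element $(r',f')$ near a transverse $x$. Its simplices which meet $Q_2$ lie in $K_1$. Interpolate $\chi f'$ affinely on $K_1$, and cut $K_1$ by all the hyperplanes. The preimages of the boxes are unions of the resulting cells. The proof of Lemma~\ref{transverse}(1) shows that these cells persist. So transversality is open, and the $Y_x$ form a family.

Finally, given finitely many elements and sets $S$ transverse to them, we can add a further box to each $S$ by choosing its $2n$ hyperplanes generically in turn. So this is a cutting system. By Lemma~\ref{cutting}, $|F|$ is contractible, and by Lemma~\ref{straight} so is $|\Tri_A|$. This proves $(\ast_{j-1})$, and hence $(\ast_0)$.

\medskip\noindent
{\bf Families.}
We show by induction on $k$ that $|\Tri_A|\to B$ is $k$-connected for all families. By $(\ast_0)$ this holds for $k=0$. Cut by all triangulations of $A$. Each $F_S$ is the presheaf associated to the family of patches $A_S$ over $U_S$. If $S$ is a singleton, the underlying polyhedron of this family can be identified with a fixed complex. Then $|F_S|\simeq U_S$ by Corollary~\ref{fibers} and $(\ast_0)$. Lemma~\ref{cutting} gives the inductive step.
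\end{proof}

\subsection{Finality}

\begin{definition}\label{def.tri}
Let $X$ be a presheaf on $\Poly$. A presheaf $G\to X$ is \emph{invariant} if, for each subdivision $L'\to L$, the map $G(L)\to G(L')\times_{X(L')}X(L)$ is an equivalence. A map over $X$ is a \emph{subdivision equivalence} if it induces an equivalence on spaces of maps over $X$ into each invariant $G$. An element $t\in X(K)$ \emph{triangulates} $X$ if $t\colon\sy(K)\to X$ is a subdivision equivalence.
\end{definition}

The invariant presheaves over $X$ are the presheaves on the category of elements of $X$ with subdivisions inverted. So $t$ triangulates $X$ exactly when it is final in this localization. Subdivision equivalences are closed under colimits.

\begin{theorem}\label{final}
Each smooth triangulation $t\colon K\to M$ triangulates $\sE_M$.
\end{theorem}

\begin{proof}
Let $B_q$ be the space of chains $L_q\to\dots\to L_0\to M$, consisting of $q$ linear embeddings and an element of $\sE_M(L_0)$. The bar construction presents $\sE_M$ as the realization of $q\mapsto B_q\times\sy(L_q)$. Here and below, the representable factor depends on the component.

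By Example~\ref{chains}, $B_q$ carries a family of patches $A^q$. Put $W_{q,r}=N_r(\Tri_{A^q})$. A point consists of a chain in $B_q$ and a chain $K_r\to\dots\to K_0\to M$ of smooth triangulations, in each of which every $L_i$ appears, subdivided, as a subcomplex. Write $K_r|L_q$ for the subcomplex corresponding to $L_q$. Deleting terms makes $W$ a bi-semi-simplicial space. Let $Z_1$, $Z_2$ and $Z$ be the realizations of
\[
W_{q,r}\times\sy(L_q),\qquad W_{q,r}\times\sy(K_r|L_q),\qquad N_r(\Tri)\times\sy(K_r).
\]
There are maps over $\sE_M$
\[
\sE_M\longleftarrow Z_1\longleftarrow Z_2\longrightarrow Z\xleftarrow{~t~}\sy(K).
\]
The first is an equivalence, by Theorem~\ref{patches} for the families $A^q$. The second is a colimit of subdivisions, so it is a subdivision equivalence. The presheaf $Z$ is the colimit of a diagram of subdivisions, whose indexing category is weakly contractible by Theorem~\ref{C}. So the last map is a subdivision equivalence too.

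The point $(t,t)\in W_{0,0}$ lifts the last map to $\sy(K)\to Z_2$. Hence, after inverting subdivision equivalences, $\sy(K)$ is a retract of the final object $Z_2$. It is therefore final.
\end{proof}

\section{Local presheaves}
We show that the local part of $\sE_M$ carries the same information as the tangent bundle of $M$.

\subsection{Cones}
A \emph{cone} is a complex which is the closed star of one of its vertices.

\begin{definition}
The \emph{local part} $F^{\loc}$ of a presheaf $F$ on $\Poly$ is the right Kan extension of its restriction to the full subcategory of cones. We call $F$ \emph{local} if $F\to F^{\loc}$ is an equivalence.
\end{definition}

Thus maps into a local presheaf can be computed after restricting to cones.

\begin{lemma}\label{stars}
There is a canonical equivalence $F^{\loc}(K)\simeq\limit_{\sigma\in K}F(\st(\sigma))$.
\end{lemma}

\begin{proof}
Closed stars are cones, so it suffices to show that $\colim_\sigma\Lin(S,\st(\sigma))\simeq\Lin(S,K)$ for each cone $S$. Each $\Lin(S,\st(\sigma))$ is a union of components of $\Lin(S,K)$. Fix $\phi\colon S\to K$, and let $\sigma_0$ be the carrier of the image of the apex. The simplices $\sigma$ with $\phi(S)\subset\st(\sigma)$ form a subcomplex of $K$. Each maximal simplex of $S$ contains the apex, so this subcomplex contains $\sigma_0$ and is closed under joining with $\sigma_0$. It is therefore contractible.
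\end{proof}

\subsection{Forms}\label{sec.forms}
Let $V$ be a vector bundle on a complex $K$. A \emph{$V$-valued form} $\omega$ is a continuous $V$-valued $1$-form on each closed simplex, compatible with restriction to faces. It is \emph{nondegenerate} if each $\omega_x\colon C_xK\to V_x$ is injective.

\begin{definition}
For a vector bundle $V$ over a space $X$, the space $\Form_V(K)$ consists of the pairs $(\phi,\omega)$, with $\phi\colon K\to X$ continuous and $\omega$ a nondegenerate $\phi^*V$-valued form.
\end{definition}

Base spaces are assumed to have the homotopy type of CW complexes. We write $\Mono(V,W)$ for the space of fiberwise injective bundle maps, covering arbitrary maps of base spaces. For a space $Z$, we write $Z^-$ for the presheaf $K\mapsto\Map(K,Z)$.

\begin{lemma}\label{forms}
\begin{enumerate}
\item The presheaves $\Form_V$ and $Z^-$ are local.
\item Differentiation $\sE_N\to\Form_{\mathsf TN}$ identifies $\sE_N^{\loc}$ with $\Form_{\mathsf TN}$.
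\item The maps
\[
\Mono(V,W)\to\Map(\Form_V,\Form_W)\quad\text{and}\quad\Map(X,Z)\to\Map(\Form_V,Z^-)
\]
are equivalences.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\Fl_V(\sigma)$ be the space of pairs consisting of a point $p\in X$ and a simplexwise linear injection $C_\sigma\to V_p$. For $\sigma\subset\tau$, passing to the tangent cone along $\tau$ defines a map $\Fl_V(\sigma)\to\Fl_V(\tau)$. An element of $\Form_V(K)$ is exactly a compatible family of continuous maps $\sigma\to\Fl_V(\sigma)$ from the closed simplices. This is the Bousfield--Kan formula for a homotopy limit, so
\begin{equation}\label{holim}
\Form_V(K)=\limit_{\sigma\in K}\Fl_V(\sigma).
\end{equation}

Regard elements of $\Fl_V(\sigma)$ as constant forms on $\st(\sigma)$. Contracting $\st(\sigma)$ linearly to the barycenter of $\sigma$, without rescaling the form, is a deformation retraction of $\Form_V(\st(\sigma))$ onto these. So (\ref{holim}) gives an equivalence $i\colon\Form_V(K)\to\limit_\sigma\Form_V(\st(\sigma))$.

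A point of the target is a compatible family of maps $\sigma\to\Form_V(\st(\sigma))$. Evaluating the member indexed by $x\in\sigma$ at the point $x$ defines a map back to $\Form_V(K)$. This is left inverse both to $i$ and to the restriction map. So the restriction map is an equivalence, and Lemma~\ref{stars} applies. The same argument, without forms, treats $Z^-$.

(2) By (1) it suffices to consider a cone $S$, with apex $v$. We have seen that evaluation at $v$ gives $\Form_{\mathsf TN}(S)\simeq\Fl_{\mathsf TN}(v)$. It also gives $\Emb(S,N)\simeq\Fl_{\mathsf TN}(v)$. Indeed, a compact family in $\Fl_{\mathsf TN}(v)$ exponentiates, after scaling, to a family of embeddings. And a compact family of embeddings can be shrunk toward $v$ until the straight-line homotopy to its differential, in normal coordinates, consists of embeddings.

(3) By (1) we may restrict to cones. For a cone $S$, the map $\Form_V(S)\to\Map(S,X)\simeq X$ is a fibration. So on cones, $\Form_V$ is the colimit over $p\in X$ of the presheaves $\Form_{V_p}$. Both sides of each map are thus limits over $X$, and we may assume that $X$ is a point and $V=\RR^n$.

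On cones, $\Form_{\RR^n}$ is equivalent to the presheaf of simplexwise affine embeddings into $\RR^n$. This is $\colim_i\sy(\Delta_i)$, for a sequence of $n$-simplices $\Delta_i$ exhausting $\RR^n$, each in the interior of the next. So the two targets are $\limit_i\Form_W(\Delta_i)\simeq\Mono(\RR^n,W)$ and $\limit_i\Map(\Delta_i,Z)\simeq Z$.
\end{proof}

\section{An h-principle}\label{sec.h}
We show that the obstructions to smoothing away the creases of an embedding are local, in every codimension.

\subsection{Linear corrections}
In the next lemma, $V$ is a smooth subbundle of a trivial bundle on $K$, with an arbitrary continuous metric. The derivative $d\phi$ of a section is projected back to $V$. Norms are supremum norms.

\begin{lemma}\label{linear}
For each complex $K$ and $c>0$ there is a constant $C$ with the following property. Let $\omega$ be a $V$-valued form with $|\omega|\leq c^{-1}$, and with $|\omega_xv-\omega_xv'|\geq c|v-v'|$ for all $v,v'\in C_xK$. For each $V$-valued form $\eta$ and $\epsilon>0$, there are a smooth section $\phi$ and a continuous endomorphism $B$ of $V$ with
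\[
|\phi|<\epsilon,\qquad|\eta-d\phi-B\omega|<\epsilon,\qquad|d\phi|+|B|<C|\eta|+\epsilon.
\]
\end{lemma}

\begin{proof}
By induction on $d$, we subtract terms $d\phi+B\omega$ from $\eta$ so as to make it small on the whole tangent cone at each point of the $d$-skeleton. Each of the $\dim K+1$ stages will multiply $|\eta|$ by at most a constant, up to an arbitrarily small error.

Let $\sigma$ be a $d$-simplex. By induction and continuity, $\eta$ is small at the points of $\sigma$ near $\partial\sigma$. Choose a bump function $\lambda$, supported in the interior of $\sigma$ and equal to $1$ away from those points. Along $\sigma$, define $B$ to be $\lambda\eta\circ(\omega|_{\mathsf T\sigma})^{-1}$ on $\omega(\mathsf T\sigma)$ and zero on its orthogonal complement. Extend it continuously, with support near that of $\lambda$ and without increasing its norm.

Near the interior of $\sigma$, use coordinates $(p,z)$. Here $p$ is an affine projection to the span of $\sigma$, and the $z_w$ are the barycentric coordinates of the vertices $w$ of the link. Along $\sigma$ the form $\lambda\eta-B\omega$ vanishes on $\mathsf T\sigma$, so it equals $\sum_w\eta_w(p)\,dz_w$. Approximate the $\eta_w$ by smooth sections supported in the interior of $\sigma$. In a trivialization of $V$ near $\sigma$, put
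\[
\phi(p,z)=\beta\Bigl(\frac1r\sum_wz_w\Bigr)\sum_w\eta_w(p)\,z_w,
\]
where $\beta$ is a fixed bump function equal to $1$ near $0$.

Then $|\phi|=O(r)$, and $|d\phi|$ is at most a constant times $|\eta|$, plus $O(r)$. Along $\sigma$, the form $d\phi+B\omega$ approximates $\lambda\eta$, and so the remainder is small there. The supports can be chosen to miss every other simplex of dimension at most $d$. This completes the induction.
\end{proof}

The conclusion is convex in $(\phi,B)$, and is open in the data. So by a partition of unity the lemma holds for families over a disk, with $\phi=0$ and $B=0$ on any closed set near which $\eta=0$.

\subsection{Removing creases}
For a complex $Y$ we write $\Form(Y)=\Form_{\mathsf TN}(Y)$. For a closed smooth manifold $Y$ we write $\Form(Y)=\Mono(\mathsf TY,\mathsf TN)$.

\begin{theorem}\label{h}
Let $K\to Y$ be a subdivision of a complex, or a smooth triangulation of a closed manifold. For each smooth manifold $N$, the square
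\[
\xymatrix{
\Emb(Y,N)\ar[r]\ar[d]&\Emb(K,N)\ar[d]\\
\Form(Y)\ar[r]&\Form(K)
}
\]
is a pullback of spaces.
\end{theorem}

\begin{proof}
Embed $N$ in $\RR^m$, with tubular retraction $\rho$, and identify nearby tangent spaces by projection. Call a form on $K$ a \emph{$Y$-form} if it is pulled back from $Y$. Continuous bundle isomorphisms preserve this property.

Both lower terms fiber over $\Map(K,N)$. So the pullback is equivalent to the space $P$ of pairs $(g,\alpha)$, where $g\in\Emb(K,N)$ and $\alpha_t$ is a path of nondegenerate $g^*\mathsf TN$-valued forms from $dg$ to a $Y$-form. Take a family in $P$ over $D^k$ which, near $\partial D^k$, consists of embeddings of $Y$ with constant paths. We deform it into $\Emb(Y,N)$ relative to $\partial D^k$. The parameter is suppressed from the notation, and all choices are uniform in it.

Put $V=g^*\mathsf TN$. By compactness, all $\alpha_t$ satisfy the bounds of Lemma~\ref{linear} for a single $c$. Choose $\delta>0$ so that, on each tangent cone of $K$, a map whose derivative is bounded by $2\delta$ has Lipschitz constant less than $c/2$. In particular, forms within $2\delta$ of some $\alpha_t$ are nondegenerate. Say that a pair $(h,A)$, consisting of $h\in\Emb(K,N)$ and a continuous isomorphism $A\colon V\to h^*\mathsf TN$, \emph{follows $\alpha_t$ within $\delta$} if $|A^{-1}dh-\alpha_t|<\delta$. We use the following observation.
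\begin{itemize}
\item[$(\dagger)$] Given such a pair, each smooth $h'$ which is uniformly close enough to $h$, and satisfies $|A^{-1}dh'-\alpha_t|<\delta$, is an embedding.
\end{itemize}
Indeed, cover $K$ by finitely many small conical neighborhoods on which $A$ and $\alpha_t$ are nearly constant. On each of them $h'$ is bi-Lipschitz, by the choice of $\delta$. Pairs of points not contained in one of them are separated by $h'$, since they are separated by $h$.

\medskip\noindent
{\bf Following the path.}
Fix $\delta'$ much smaller than $\delta$, in terms of $c$, the constant $C$ of Lemma~\ref{linear}, and $K\to Y$. Divide $[0,1]$ into intervals $[t_j,t_{j+1}]$ on which $\alpha_t$ varies by less than $\delta'$. Suppose $(h,A)$ follows $\alpha_{t_j}$ within $\delta'$, as $(g,\mathsf{id})$ does for $j=0$.

Give $h^*\mathsf TN$ the metric transported by $A$. Apply Lemma~\ref{linear} to
\[
\omega=A\alpha_{t_{j+1}},\qquad\eta=\omega-dh,
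\]
noting that $|\eta|<2\delta'$. For $\tau\in[0,1]$ put
\[
h_\tau=\rho(h+\tau\phi),\qquad A_\tau=(1-\tau B)A.
\]
Then $dh_\tau=dh+\tau\,d\phi+O(\epsilon)$. The implied constant depends on $h$ and $A$, but $\epsilon$ is chosen after these.

By $(\dagger)$, each $h_\tau$ is an embedding. The pairs $(h_\tau,A_\tau)$ follow $\alpha_t$ within $\delta$ for all $t\in[t_j,t_{j+1}]$. Moreover $dh_1=(1-B)\omega+O(\epsilon)$, so that $(h_1,A_1)$ follows $\alpha_{t_{j+1}}$ within $\delta'$. Since $C$ does not depend on $A$, this step can be repeated.

We obtain a path $(g_s,A_s)$, stationary near $\partial D^k$, which follows $\alpha_s$ within $\delta$ and ends within $\delta'$ of $\alpha_1$. Equip $g_s$ with the path of forms which runs straight from $dg_s$ to $A_s\alpha_s$, and then along $A_s\alpha_t$ for $t\geq s$. This is a deformation in $P$. At its end, the path is the straight segment from $dg_1$ to the $Y$-form $\theta=A_1\alpha_1$.

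\medskip\noindent
{\bf Smoothing.}
We approximate $g_1\colon Y\to\RR^m$ by a map $Sg_1$ which is smooth on $Y$. If $Y$ is a manifold, we use convolution in charts and a partition of unity. If $Y$ is a complex, we use Bernstein polynomials of high degree on its simplices; these are compatible with restriction to faces.

In either case, up to an error tending to zero, the derivative of $Sg_1$ at $x$ in a coordinate or edge direction is an average of derivatives of $g_1$, with weights concentrating at $x$. Now $A_1$ is continuous, and so is $\theta$ on $Y$ or on each closed simplex of $Y$. Hence $|A_1^{-1}(dSg_1-\theta)|$ is eventually at most a fixed multiple of $\delta'$, and so is less than $\delta$.

By $(\dagger)$, the straight-line homotopy from $g_1$ to $Sg_1$, followed by $\rho$, consists of embeddings. We cut this homotopy off within the collar of $\partial D^k$ where $g_1$ is already smooth on $Y$. We equip each stage with the straight segment from its differential to $\theta$. Finally, we slide $\theta$ linearly to the differential of the resulting embedding of $Y$. All these forms are nondegenerate, since they lie within $\delta$ of $\alpha_1$ when measured through $A_1$. This completes the deformation into $\Emb(Y,N)$.
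\end{proof}

Together with Lemma~\ref{forms}(2) and Theorem~\ref{final}, this has the following consequence.

\begin{cor}\label{examples}
For each smooth manifold $N$, the presheaf $\sE_N$ is Euclidean and flexible. If $N$ is closed, it is a manifold presheaf.
\end{cor}

\section{Manifold presheaves}
We now combine the preceding sections.

\subsection{Full faithfulness}

\begin{lemma}\label{formula}
Let $t\in X(K)$ triangulate a presheaf $X$, and let $F$ be flexible. Then
\[
\Map(X,F)\longrightarrow F(K)\underset{F^{\loc}(K)}\times\Map(X^{\loc},F^{\loc})
\]
is an equivalence.
\end{lemma}

\begin{proof}
We have $\Map(X^{\loc},F^{\loc})\simeq\Map(X,F^{\loc})$. Fix a map $X\to F^{\loc}$. Over it, the fiber of the source is the space of sections of $G=X\times_{F^{\loc}}F\to X$. The fiber of the target is the space of lifts of $t$ to $G$. Flexibility implies that $G$ is invariant, so these agree by Definition~\ref{def.tri}.
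\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Choose a smooth triangulation $K\to M$. By Theorem~\ref{final}, Corollary~\ref{examples}, and Lemmas~\ref{formula} and~\ref{forms},
\[
\Map(\sE_M,\sE_N)~\simeq~\Emb(K,N)\underset{\Form_{\mathsf TN}(K)}\times\Mono(\mathsf TM,\mathsf TN).
\]
The map from $\Emb(M,N)$ to the right side is given by restriction and differentiation. It is an equivalence by Theorem~\ref{h}.
\end{proof}

\subsection{Characterization}
We include a proof of the Cairns--Whitehead theorem in the form we need.

\begin{lemma}\label{CW}
Let the complex $K$ be a closed $n$-manifold, let $V$ be a vector bundle of rank $n$ on $K$, and let $\omega$ be a nondegenerate $V$-valued form. There are a smooth triangulation $f\colon K\to M$ and an isomorphism $V\cong f^*\mathsf TM$ under which $\omega$ is homotopic to $df$ through nondegenerate forms.
\end{lemma}

\begin{proof}
Each $\omega_x$ is surjective, by invariance of domain. The vertices of $K\subset\RR^m$ are affinely independent. So $\omega$ extends to a bundle map $K\times\RR^m\to V$ locally, and then globally by a partition of unity. Approximate its kernel by a smooth field $\nu$ of $(m-n)$-planes, defined near $K$. Then $V\cong\RR^m/\nu$. Under this isomorphism $\omega$ is close to the form $\pi$ given by projection, which is therefore nondegenerate.

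For small $\epsilon$, the map $(x,v)\mapsto x+v$, on the vectors $v\in\nu_x$ with $|v|<\epsilon$, is bi-Lipschitz. Indeed, for nearby $x$ and $x'$, projection along $\nu_{x'}$ bounds the distance between the images below by $(c-C\epsilon)|x-x'|$, for constants $c,C>0$. By invariance of domain, the image is an open neighborhood of $K$.

The map $w(x+v)=v$ is Lipschitz, and its derivative along $\nu_x$ is the identity. Mollify $w$ at a scale $\kappa\ll\epsilon$, and project orthogonally to $\nu$. This gives a smooth section $s$ of $\nu$. Since $\nu$ and the projection $x+v\mapsto x$ are Lipschitz, mollification changes $w$, and its derivative along $\nu_x$, by $O(\kappa)$. So on each disk of radius $\epsilon/2$ in $x+\nu_x$, the section $s$ is $C^1$-close to $v\mapsto v$. It thus has exactly one zero $f(x)=x+v(x)$ there, and this zero is nondegenerate.

Hence these zeros form a smooth manifold $M$, transverse to the disks. By the implicit function theorem, $f$ is smooth on each simplex. It is bi-Lipschitz, being a section of the disks. The projection $f^*\mathsf TM\to\RR^m/\nu$ is an isomorphism. It carries $df$ to a form which differs from $\pi$ by $O(|v|)$, and so is close to $\omega$. The straight segment between them is the required homotopy.
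\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Corollary~\ref{examples} and Theorem~\ref{A}, only essential surjectivity remains. Let $F$ be a manifold presheaf, with $F^{\loc}\simeq\Form_V$ for a bundle $V$ over $X$, and let $t\in F(K)$ triangulate it. Then $t$ determines $(\phi,\omega)\in\Form_V(K)$.

For each space $Z$, the presheaf $Z^-$ is local and inverts subdivisions. By Lemma~\ref{forms}(3) and Definition~\ref{def.tri},
\[
\Map(X,Z)\simeq\Map(F,Z^-)\simeq\Map(K,Z).
\]
So $\phi\colon K\to X$ is an equivalence. Apply Lemma~\ref{CW} to $\phi^*V$ and $\omega$. We obtain a smooth triangulation $f\colon K\to M$, and an equivalence $u\colon F^{\loc}\simeq\sE_M^{\loc}$ under $\sy(K)$.

Both $F$ and $\sE_M$ are flexible, and both are triangulated by $K$. By Lemma~\ref{formula}, $u$ and $u^{-1}$ lift to maps $F\to\sE_M$ and $\sE_M\to F$ under $\sy(K)$. Each composite is a map under $\sy(K)$ which induces the identity on local parts. By Lemma~\ref{formula} again, each composite is equivalent to the identity.
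\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $\gamma$ be the universal bundle over $\mathsf{BO}(n)$, and let the complex $K$ be a closed $n$-manifold. Then $\Form_\gamma(K)$ is the space of pairs consisting of a bundle of rank $n$ on $K$ and a nondegenerate form. By (\ref{holim}) it is equivalent to $\limit_\sigma\Fl(\sigma)$, and this describes the functoriality intended in the statement.

Let $\mathsf{Sm}(K)$ be the coproduct, over $[M]$, of the homotopy quotients by $\Diff(M)$ of the spaces of smooth triangulations $K\to M$. By Theorem~\ref{C}, $\colim_K\mathsf{Sm}(K)\simeq\coprod_{[M]}\mathsf B\Diff(M)$. It remains to show that the natural map
\[
\mathsf{Sm}(K)\longrightarrow\Form_\gamma(K),\qquad(M,f)\longmapsto(f^*\mathsf TM,df),
\]
is an equivalence. It is surjective on components by Lemma~\ref{CW}.

The space of paths from $(M,f)$ to $(M',f')$ is the homotopy fiber of $\Emb(M,M')\to\Emb(K,M')$ over $f'$. By Theorem~\ref{h}, this is the homotopy fiber of $\Mono(\mathsf TM,\mathsf TM')\to\Form_{\mathsf TM'}(K)$ over $df'$. The latter is the space of isomorphisms $f^*\mathsf TM\cong f'^*\mathsf TM'$ together with a path of nondegenerate forms from $df$ to $df'$. That is the corresponding space of paths in $\Form_\gamma(K)$.
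\end{proof}

\end{document}
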